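# Decompositions of iterates and periodic curves for all non-special rational functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pakovich proved that the iterates of a general rational function have no non-trivial decompositions. We treat every rational function $A$ of degree $m\ge2$ that is not a power, Chebyshev or Lattès map. We show that all decompositions of all iterates of $A$ are induced by decompositions of a single iterate, whose order depends only on $m$. This proves a conjecture of Pakovich. We deduce that the functions whose iterates have only trivial decompositions form a Zariski open set. We also characterize periodic curves of split endomorphisms of $\mathbb P^1\times\mathbb P^1$ by the genera of their preimages, and bound their periods in terms of the degree alone.

## 1. Introduction

All rational functions are over $\mathbb C$. We write $A^n$ for the $n$-th iterate of $A$, and $V(A)$ for its set of critical values. A function of degree $m\ge 2$ is *special* if it is a Lattès map or is conjugate to $z^{\pm m}$ or $\pm T_m$, where $T_m$ is the Chebyshev polynomial. Genus means geometric genus.

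A decomposition $A^n=X\circ Y$ is *trivial* if $Y=\mu\circ A^j$ for some $j\ge0$ and some Möbius transformation $\mu$. Let $U_m\subset\mathrm{Rat}_m$ be the set of functions whose iterates have only trivial decompositions. Equivalently, $A\in U_m$ if every decomposition of every $A^n$ into indecomposable factors is equivalent to $A\circ\dots\circ A$.

### Previous results

**Decompositions.** The main theorem of [P1] states that $U_m$ contains a non-empty Zariski open set. The case $m\ge4$ was proved in [P2].

For non-special polynomials, Zieve and Müller [ZM] proved that all decompositions of iterates are induced by those of one iterate of bounded order. Pakovich [P3] proved the same for *tame* rational functions, that is, those for which $A(x)=A(y)$ has no component of genus at most one other than the diagonal. In the introduction of [P3] he conjectured it for all non-special functions. Tameness excludes, among others, all functions of degree 2 or 3 and all functions with a right factor of such a degree. For arbitrary $A$, a bound depending also on $\deg X$ was proved in [P4].

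**Periodic curves.** Consider irreducible curves in $\mathbb P^1\times\mathbb P^1$ that are not vertical or horizontal lines. For general $A$ and $B$, every such $(A,B)$-periodic curve has period one [P1]. For non-special polynomials, the period is bounded in terms of the degree (Ghioca and Nguyen [GN]). For non-special rational functions, Pakovich [P6] recently obtained a bound depending on the pair $(A,B)$, using a theorem of Beaumont. He notes there that no bound depending only on the degrees is known.

### New results

**Theorem A.** *For every $m\ge2$ there is $N=N(m)$ with the following property. Let $A$ be a non-special rational function of degree $m$, and let $A^n=X\circ Y$ with $n\ge N$. Then there are $i,j\ge0$ with $i+j=n-N$ and rational functions $X',Y'$ such that*
$$X=A^i\circ X',\qquad Y=Y'\circ A^j,\qquad X'\circ Y'=A^N .$$

**Theorem B.** *For every $m\ge 2$, the set $U_m$ is itself Zariski open, and it contains every indecomposable polynomial of degree $m$. There is $N_1=N_1(m)$ such that $A\in U_m$ if and only if $A^{N_1}$ has only trivial decompositions. A quadratic function lies outside $U_2$ if and only if its deck involution interchanges its two critical values.*

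In particular, Theorem B contains the main theorem of [P1].

**Theorem C.** *Let $A,B$ be rational functions of degree at least two, not both special. Let $C\subset\mathbb P^1\times\mathbb P^1$ be an irreducible curve that is not a vertical or horizontal line. The following are equivalent.*

1. *For every $n\geq1$, the curve $(A^n,B^n)^{-1}(C)$ has a component of genus at most one.*
2. *$(A^k,B^l)(C)=C$ for some $k,l\ge1$.*

*When these hold, $k$ and $l$ can be chosen bounded in terms of $\deg A$ and $\deg B$. In particular, if $C$ is $(A,B)$-periodic, then $\deg A=\deg B=m$ and the period of $C$ divides an integer $P(m)$ depending only on $m$.*

Applied to graphs, Theorem C shows that a non-constant rational function commuting with some iterate of a non-special $A\in\mathrm{Rat}_m$ commutes with $A^{P(m)}$.

The hypotheses cannot be dropped. Theorem A fails for $z^{6^n}=z^{2^n}\circ z^{3^n}$, and Theorem C fails for $A=B=z^2$ and the line $y=2x$. Our constants are not explicit, because Lemma 6.1 uses a compactness argument.

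### Method

We study the field generated by a generic backward orbit of $A$, and show that it determines the dynamics up to iteration (Proposition 5.1). It follows that the new components of $A^n(x)=A^n(y)$ have genus at least two for large $n$. They must then have large degree, and this gives Theorem A.

Section 3 reproves, in the form we need, results closely related to [P4] and [P5]. The Northcott property is applied to backward orbits in a similar way in work on the dynamical Mordell–Lang conjecture, for example [LH]. Step 2 of Proposition 5.1 is modelled on the affine structure on leaves in [LM].

## 2. Standard facts

Besides Lüroth's theorem, the Riemann–Hurwitz formula and Abhyankar's lemma, we use the following facts about maps of degree at least two.

**(F1)** ([M1, §§2–5]; [P4, Lemma 2.12].) A function $A$ is special if and only if there is $\nu:\mathbb P^1\to\mathbb N\cup\{\infty\}$ with
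$$\sum_p\bigl(1-1/\nu(p)\bigr)=2,\qquad \nu(A(z))=\nu(z)\deg_zA\quad\text{for all }z.$$
Suppose that $A^r\circ\theta=\theta\circ\varphi$, where $r\ge1$ and $\theta:E\to\mathbb P^1$ is non-constant. If $\varphi$ is an endomorphism of a curve $E$ of genus one, or a special function on $E=\mathbb P^1$, then $A$ is special. Apart from flexible Lattès maps, there are finitely many conjugacy classes of special functions of each degree.

**(F2)** (Ritt [R2].) Two commuting rational functions, not both special, have a common iterate.

**(F3)** (Moriwaki [Mo].) If $\Bbbk\subset\mathbb C$ is finitely generated over $\mathbb Q$, there is a height $h$ on $\mathbb P^1(\Bbbk)$ with finite sublevel sets such that $h\circ B=(\deg B)h+O(1)$ for each $B\in\Bbbk(z)$. Consequently, a sequence $\eta_0,\eta_1,\ldots\in\mathbb P^1(\Bbbk)$ with $B(\eta_{n+1})=\eta_n$ has bounded height, takes finitely many values, and is therefore periodic.

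**(F4)** ([M2].) A function $A$ has infinitely many periodic points, and all but finitely many are repelling. If $0$ is a repelling fixed point with multiplier $\lambda$, there is a transcendental meromorphic *Poincaré function* $\Phi$ on $\mathbb C$ with $\Phi(0)=0$, $\Phi'(0)=1$ and $\Phi(\lambda z)=A(\Phi(z))$. If some iterate of $A$ has a finite backward invariant set with at least two points, then $A$ is conjugate to $z^{\pm m}$.

## 3. Towers

We work inside a fixed algebraic closure of $\mathbb C(t)$. A *function field* is a subfield that is finite over $\mathbb C(x)$ for some non-constant $x$. A subfield has *low genus* if every function field in it has genus at most one. Field automorphisms fix $\mathbb C$ pointwise unless stated otherwise.

Let $\deg A=m\ge2$. An *$A$-tower* is a sequence $(x_n)_{n\in\mathbb Z}$ of non-constant elements with $A(x_{n+1})=x_n$. Put
$$K_n=\mathbb C(x_n),\qquad \Omega=\bigcup_n K_n .$$
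We call $\Omega$ the *field* of the tower. Its *shift* is the automorphism $\sigma$ of $\Omega$ given by $\sigma(x_n)=x_{n+1}$. Every function field in $\Omega$ is rational. The sequence $(x_{rn})$ is an $A^r$-tower with the same field and with shift $\sigma^r$.

For a function field $F\supset K_0$ and $j\ge0$, put $F_j=FK_j$ and $d_j=[F_j:K_j]$. The sequence $d_j$ is non-increasing. Let $\pi_j$ be the covering of $\mathbb P^1$ given by the function $x_j$ on the smooth curve with function field $F_j$. The equality $d_{j+1}=d_j$ holds exactly when the normalized pullback $A^*\pi_j$ is connected, and then $\pi_{j+1}\cong A^*\pi_j$. Isomorphisms of coverings are over the identity of $\mathbb P^1$.

**Lemma 3.1.** *There is $T=T(m,D)$ with the following property. Suppose that $d_j=d\le D$ and $F_j$ has genus at most one for $b\le j\le b+T$. Then $d_j=d$ for all $j\ge b$, and there is $1\le r\le T$ such that $\pi_{j+r}\cong\pi_j$ for all $j\ge b+T$.*

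*Proof.* Choose $s$ with $m^s>2D$, and put $Q=(D!)^{2m^s}$ and $T=Q+s$. By Riemann–Hurwitz, each $\pi_j$ in the given range has at most $2D$ branch points.

Let $b\le j\le b+Q$. If $\pi_j$ had a branch point $p\notin V(A^s)$, all $m^s$ points of $A^{-s}(p)$ would be branch points of $\pi_{j+s}$, which is impossible. So $\pi_j$ is unbranched outside $V(A^s)$, a set of fewer than $2m^s$ points.

There are at most $Q$ such coverings of degree $d$. Hence $\pi_a\cong\pi_{a+r}$ for some $b\le a<a+r\le b+Q$. The successive pullbacks of $\pi_a$ therefore repeat with period $r$ and are all connected. ∎

**Corollary 3.2.** *If $K_0\subset L\subset\Omega$ and $[L:K_0]\le D$, then $L\subset K_{DT(m,D)}$.*

*Proof.* Take $F=L$. Then $d_j=1$ for large $j$. So Lemma 3.1 gives $d_{b+T}<d_b$ whenever $d_b>1$. ∎

**Proposition 3.3.** *Let $A$ be non-special, and let $M\supset\Omega$ have low genus. Then $M$ is the field of an $\tilde A$-tower whose shift restricts to $\sigma^r$ on $\Omega$. Here $\tilde A$ is non-special of degree $m^r$, and $r\geq1$ is bounded in terms of $m$.*

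*Proof.* Let $F$ be a function field with $K_0\subset F\subset M$, and put $d=\lim d_j=[F\Omega:\Omega]$. By Lemma 3.1, there are $a$ and $r\le T(m,d)$ such that $d_j=d$ and $\pi_{j+r}\cong\pi_j$ for all $j\ge a$. We claim that
$$d\le\max(60,4m).\tag{1}$$

For $j\ge a$, the monodromy group of $\pi_{j+1}$ embeds in that of $\pi_j$. By periodicity, all these groups are isomorphic to one group $G$. Hence the Galois closures $\hat\pi_j:E_j\to\mathbb P^1$ satisfy $\hat\pi_{j+1}\cong A^*\hat\pi_j$.

The isomorphism $\hat\pi_{j+r}\cong\hat\pi_j$ gives an endomorphism $\varphi_j$ of $E_j$ with
$$\hat\pi_j\circ\varphi_j=A^r\circ\hat\pi_j.$$
Since $\deg\varphi_j>1$, the genus of $E_j$ is at most one. By (F1), $E_j\cong\mathbb P^1$ and $\varphi_j$ is non-special.

Suppose $|G|>\max(60,4m)$. As a finite subgroup of $\mathrm{PGL}_2(\mathbb C)$, the group $G$ is then cyclic of order $q$ or dihedral of order $2q$, with $q>2m$. So $\hat\pi_j$ has exactly two points of local degree $q$, and its other local degrees are at most two. Let $S_j$ be the image of these two points.

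Over $z\in A^{-1}(S_j)$, the local degree of $\hat\pi_{j+1}$ is $q/\gcd(q,\deg_zA)>2$. Thus $A^{-1}(S_j)\subset S_{j+1}$, and so $A^{-r}(S_a)\subset S_a$. The two-point set $\hat\pi_a^{-1}(S_a)$ is therefore backward invariant under $\varphi_a$. This makes $\varphi_a$ special, a contradiction. Since $d\le|G|$, (1) follows.

By (1), we can choose $F$ with $F\Omega=M$, and $r$ is bounded in terms of $m$. The field $F_a$ is rational because $E_a$ is, say $F_a=\mathbb C(u_0)$. There is an isomorphism $F_a\to F_{a+r}$ sending $x_a$ to $x_{a+r}$. Since
$$M=F_a\otimes_{K_a}\Omega=F_{a+r}\otimes_{K_{a+r}}\Omega,$$
this isomorphism and $\sigma^r$ together define an automorphism $\tilde\sigma$ of $M$.

Put $u_n=\tilde\sigma^n(u_0)$. Then $\mathbb C(u_n)=F_{a+nr}$ for $n\ge0$. Writing $u_0=\tilde A(u_1)$, we see that $(u_n)$ is an $\tilde A$-tower with field $M$ and shift $\tilde\sigma$. If $x_a=\theta(u_0)$, then $\theta\circ\tilde A=A^r\circ\theta$. So $\tilde A$ has degree $m^r$, and it is non-special by (F1). ∎

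## 4. Towers have no deck transformations

A *place* of $\Omega$ is a proper valuation ring containing $\mathbb C$. Places correspond bijectively to sequences $\xi=(\xi_n)_{n\in\mathbb Z}$ in $\mathbb P^1$ with $A(\xi_{n+1})=\xi_n$. The value of $R(x_n)$ at $\xi$ is $R(\xi_n)$. Automorphisms of $\Omega$ permute the places. An element that is a unit at every place is constant.

**Proposition 4.1.** *If $A$ is non-special, then $\operatorname{Aut}(\Omega/K_0)$ is trivial.*

*Proof.* Put
$$G_n=\operatorname{Aut}(\Omega/K_n)=\sigma^nG_0\sigma^{-n},\qquad G=\bigcup_{n\in\mathbb Z}G_n,$$
and suppose that $G_0\ne1$. The groups $G_n$ decrease and have trivial intersection. So the index $[G_n:G_{n+1}]$, which does not depend on $n$, is at least two. In particular, every $x_n$ has an infinite $G$-orbit. The group $G$ is normalized by $\sigma$.

**Step 1: $A$ has a periodic critical point.** For $n\ge1$, the $G_0$-orbit of $x_n$ is finite and has at least $2^n$ elements. It generates a rational function field $L_n\supset K_0$. On this field $G_0$ acts through a finite Möbius group of order at least $2^n$.

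For large $n$, this group contains an element of order at least $2^{n-1}$. Hence $L_n/K_0$ has a ramification index at least $2^{n-1}$. Each $L_n$ lies in some $K_j$, so the local degrees of the iterates of $A$ are unbounded. Some orbit must therefore pass twice through the same critical point.

Replacing $A$ by an iterate changes none of $\Omega$, $K_0$, $G$. So we may assume that $A$ has a fixed point $p$ of local degree $e\ge2$.

**Step 2: there is a non-constant $f\in\Omega$ with $g(f)/f\in\mathbb C^*$ for all $g\in G$.**

*Case $e=m$.* Take $p=\infty$, so that $A$ is a polynomial. Let $g\in G_{-n}$ with $n\ge0$. The fields $K_0$ and $g(K_0)$ lie in some $K_j$ and have the same degree over $K_{-n}$. The monodromy group of the polynomial $A^{j+n}$ contains a full cycle, so it has at most one block system with a given block size. Hence $g(K_0)=K_0$.

Thus $g(x_0)=\mu_g(x_0)$ for a Möbius transformation $\mu_g$ with $A^n\circ\mu_g=A^n$. Such a map is affine and has finite order. The group of all $\mu_g$ contains no non-trivial translation, so it is abelian and has a common fixed point $c\in\mathbb C$. Take $f=x_0-c$.

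*Case $e<m$.* Take $p=0$. Let $W$ be the set of places $\xi$ such that $\xi_n=0$ for some $n$ but not for all $n$. For $\xi\in W$, let $t=t(\xi)$ be the largest $n$ with $\xi_n=0$. Since $0$ has a non-zero preimage, $t$ takes every integer value.

Choose $c\geq1$ such that every critical point whose orbit reaches $0$ does so within $c$ steps. For $\xi\in W$ and $n>t$, the point $\xi_n$ first reaches $0$ after $n-t$ steps. So $\xi_n$ is not critical when $n>t+c$. The valuation at $\xi$ is therefore discrete. Normalized to have value group $\mathbb Z$, it is
$$v_\xi(R(x_n))=\operatorname{ord}_{\xi_n}R\qquad(n\ge t+c).$$
For $n\le t$, the number
$$\varepsilon(\xi):=e^n\,v_\xi(x_n)=e^{t}\deg_{\xi_{t+c}}A^c\in[e^t,\ m^ce^t]\tag{2}$$
does not depend on $n$.

Each $g\in G$ fixes $x_n$ for all sufficiently negative $n$. Hence $v_\xi\circ g$ is a normalized discrete valuation that agrees with $v_\xi$ on those $x_n$. Its place is not the zero sequence, because the valuation at that place is not discrete. So its place belongs to $W$ and has the same value of $\varepsilon$ as $\xi$. Thus $G$ preserves every level set of $\varepsilon$, together with the normalized valuations.

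By (2), there are two distinct non-empty level sets $W_1,W_2$, and $t$ takes finitely many values on them. Fix $n$ larger than all the corresponding numbers $t+c$, and put $S_i=\{\xi_n:\xi\in W_i\}$. These sets are finite. The point $\xi_n$ determines all earlier terms of $\xi$, so a place lies in $W_i$ if and only if $\xi_n\in S_i$. In particular, $S_1$ and $S_2$ are disjoint.

Let $R$ be a rational function with divisor
$$|S_2|\sum_{s\in S_1}[s]-|S_1|\sum_{s\in S_2}[s],$$
and put $f=R(x_n)$. Then $f$ has valuation $|S_2|$ on $W_1$ and valuation $-|S_1|$ on $W_2$, and it is a unit at all other places. The same is true of $g(f)$ for every $g\in G$. Hence $g(f)/f$ is constant.

**Step 3: conclusion.** Write $f=R(x_n)$ and $g(f)=\chi(g)f$. If $\chi(G)$ were finite, $G$ would fix a power of $f$. Since $x_n$ is algebraic over the field generated by that power, its $G$-orbit would be finite. So $\chi(G)$ is infinite.

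Since $\sigma$ normalizes $G$, the element $f_1=\sigma^{-1}(f)=R(A(x_n))$ is also an eigenvector of $G$. The irreducible curve in $(\mathbb C^*)^2$ with generic point $(f,f_1)$ thus has an infinite stabilizer, so it is a coset of a one-dimensional subtorus. Hence $f^af_1^b$ is constant for some non-zero integers $a,b$.

The set $S$ of zeros and poles of $R$ therefore satisfies $A^{-1}(S)=S$. Since $|S|\ge2$, the function $A$ is special by (F4). This is a contradiction. ∎

**Corollary 4.2.** *Suppose that a field $M$ of low genus contains an $A$-tower and a $B$-tower. If $B$ is non-special, then so is $A$.*

*Proof.* Suppose that $A$ is special, and take $\nu$ as in (F1). Consider the finite extensions of $K_0$ whose ramification indices over each $p$ divide $\nu(p)$, with no condition when $\nu(p)=\infty$. By Abhyankar's lemma, this class is closed under composita. Its union $M'$ is Galois over $K_0$ and contains $\Omega$. By Riemann–Hurwitz, $M'$ has low genus.

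We show that $M\subset M'$. Let $F$ be a function field with $K_0\subset F\subset M$, and choose $j$ at which $d_j$ has reached its limit $d$. Suppose that $\pi_j$ has a ramification index $e$ over a point $p$, where $\nu(p)<\infty$ and $e\nmid\nu(p)$.

For every $z\in A^{-n}(p)$, the local degree $\deg_zA^n$ divides $\nu(p)$, so it is not divisible by $e$. Hence $z$ is a branch point of $\pi_{j+n}$. There are at least $m^n/\nu(p)$ such points, whereas $\pi_{j+n}$ has at most $2d$ branch points. This is impossible for large $n$.

So the ramification indices of $\pi_j$ divide $\nu$. By (F1), the same holds for $A^j\circ\pi_j$. Thus $F\subset F_j\subset M'$.

Now $M'$ contains the $B$-tower. By Proposition 3.3, it is the field of a tower $(u_n)$ of a non-special function. By Proposition 4.1, $\operatorname{Aut}(M'/\mathbb C(u_0))=1$. But $M'$ is an infinite Galois extension of $\mathbb C(x_0,u_0)$, a contradiction. ∎

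## 5. The field determines the dynamics

**Proposition 5.1.** *Let $A,B$ be non-special. Suppose that an $A$-tower $(x_n)$ and a $B$-tower $(y_n)$ have the same field $\Omega$. Then their shifts $\sigma,\tau$ satisfy $\sigma^k=\tau^l$ for some $k,l\ge1$.*

*Proof.* **Step 1: a common periodic place.** After renumbering the $x_n$, we have $y_0=R_0(x_0)$ for a rational function $R_0$. Write $y_n=R_n(x_{j_n})$ for $n\ge0$, with $j_0=0$. Let $\Bbbk$ be the field generated over $\mathbb Q$ by the coefficients of $A$, $B$ and $R_0$.

Any $\gamma\in\operatorname{Aut}(\mathbb C/\Bbbk)$ extends to an automorphism $\gamma_x$ of $\Omega$ fixing all $x_n$. It also extends to an automorphism $\gamma_y$ fixing all $y_n$. The automorphism $\gamma_y^{-1}\gamma_x$ fixes $\mathbb C(y_0)$ pointwise, so it is trivial by Proposition 4.1. Thus $\gamma_x$ fixes every $y_n$, which means that $R_n^\gamma=R_n$. Therefore $R_n\in\Bbbk(z)$ for all $n$.

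Let $p$ be a periodic point of $A$, and let $\xi$ be the periodic backward orbit with $\xi_0=p$. The values $\eta_n=R_n(\xi_{j_n})$ of the $y_n$ at the place $\xi$ lie in $\mathbb P^1(\Bbbk(p))$ and satisfy $B(\eta_{n+1})=\eta_n$. By (F3), the sequence $(\eta_n)$ is periodic.

By (F4), we can choose $p$ so that both $p$ and $\eta_0=R_0(p)$ are repelling. Pass to iterates of $A$ and $B$, and change both coordinates by Möbius transformations. We may then assume that all $x_n$ and all $y_n$ vanish at $\xi$, and that $0$ is a repelling fixed point of $A$ and of $B$. Let $\lambda_1,\lambda_2$ be the multipliers, and $\Phi,\Psi$ the Poincaré functions.

**Step 2: the shifts commute.** Embed $\Omega$ in the field of meromorphic functions on $\mathbb C$ by
$$\iota(x_n)=\Phi(\lambda_1^{-n}z).$$
Evaluation at $z=0$ is evaluation at $\xi$. So the functions $\psi_n=\iota(y_n)$ satisfy $\psi_n(0)=0$ and $B\circ\psi_{n+1}=\psi_n$.

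The non-constant function $h=\Psi^{-1}\circ\psi_0$ is holomorphic near a small closed disc $\overline D$ centred at $0$. Since $B$ is injective near $0$, we have $\psi_n=\Psi(\lambda_2^{-n}h)$ near $0$ for every $n\geq 0$. This identity extends to a fixed neighbourhood of $\overline D$. Hence
$$h_n:=\lambda_2^n\psi_n\longrightarrow h$$
uniformly near $\overline D$.

Fix any larger disc $D'$ centred at $0$. For some $j$, the function $\iota(x_j)$ is injective on $D'$. For all large $n$ we have $x_j\in\mathbb C(y_n)$, so $h_n$ is injective on $D'$ as well.

For large $n$, the set $h_n(D)$ contains a fixed neighbourhood of $0$. By injectivity, $h_n$ omits that neighbourhood on $D'\setminus\overline D$. Together with the convergence near $\overline D$, this shows that $(h_n)$ is a normal family on $D'$. Any limit extends $h$ and is injective by Hurwitz's theorem.

Thus $h$ extends to an injective meromorphic function on $\mathbb C$, so it is a Möbius transformation fixing $0$. It has no finite pole, since $\psi_0=\Psi\circ h$ is meromorphic on $\mathbb C$ and $\Psi$ is transcendental. So $h(z)=cz$, and $\iota(y_n)=\Psi(c\lambda_2^{-n}z)$.

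Under $\iota$, the shifts $\sigma$ and $\tau$ are therefore the substitutions $z\mapsto z/\lambda_1$ and $z\mapsto z/\lambda_2$. In particular, they commute.

**Step 3: a common power.** Choose $b$ with $x_0\in\mathbb C(y_b)$. The field
$$L=\mathbb C(\tau^{-n}x_0:n\ge0)$$
lies in $\mathbb C(y_b)$, so $L=\mathbb C(w)$ for some $w$. It is stable under $\tau^{-1}$. It is also stable under $\sigma^{-1}$, because $\sigma^{-1}\tau^{-n}x_0=A(\tau^{-n}x_0)$.

Write $\sigma^{-1}w=A_1(w)$ and $\tau^{-1}w=B_1(w)$. The rational functions $A_1$ and $B_1$ commute. If $x_0=X(w)$ and $w=Z(y_b)$, then
$$A\circ X=X\circ A_1,\qquad B_1\circ Z=Z\circ B .$$
So $A_1$ and $B_1$ have degree at least two, and $A_1$ is non-special by (F1).

By (F2), $A_1^k=B_1^l$ for some $k,l\ge1$. Hence $\tau^l\sigma^{-k}$ fixes $x_0$. It commutes with $\sigma$, so it fixes every $x_n$ and is the identity. ∎

### Proof of the equivalence in Theorem C

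Suppose that condition 2 holds. The induced self-map of the normalization of $C$ has degree
$$(\deg A)^k=(\deg B)^l>1.\tag{3}$$
So $C$ has genus at most one. The curve $(A^{(k-1)n},B^{(l-1)n})(C)$ then has genus at most one, and it is a component of $(A^n,B^n)^{-1}(C)$.

Conversely, suppose that condition 1 holds. The image of a curve of genus at most one has genus at most one. By König's lemma, there are irreducible curves $C=C_0,C_1,\dots$ of genus at most one with $(A,B)(C_{n+1})=C_n$.

Embed their function fields compatibly in our algebraic closure. The coordinate functions $x_n,y_n$ of $C_n$ give an $A$-tower and a $B$-tower, with shifts $\sigma$ and $\tau$. The field $M=\bigcup_n\mathbb C(x_n,y_n)$ has low genus.

By Corollary 4.2, both $A$ and $B$ are non-special. By Proposition 3.3, $M$ is the field of towers of non-special functions $\tilde A,\tilde B$, whose shifts $\tilde\sigma,\tilde\tau$ extend $\sigma^r,\tau^s$ respectively. By Proposition 5.1,
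$$\tilde\sigma^{a}=\tilde\tau^{b}\quad\text{for some }a,b\ge1.\tag{4}$$
The inverse of this automorphism sends the generic point $(x_0,y_0)$ of $C$ to $(A^{ra}(x_0),B^{sb}(y_0))$. The latter is therefore also a generic point of $C$. Hence
$$(A^{ra},B^{sb})(C)=C.\tag{5}$$
This proves the equivalence. The bounds on the exponents are proved in Section 7. ∎

## 6. Proof of Theorem A

Let $\Delta_n\subset\mathbb P^1\times\mathbb P^1$ be the curve $A^n(x)=A^n(y)$, so that $\Delta_0$ is the diagonal. For $n\ge1$, let $\mathcal N_n(A)$ be the set of irreducible components of $\Delta_n$ not contained in $\Delta_{n-1}$.

The map $(A,A)$ sends each member of $\mathcal N_{n+1}(A)$ onto a member of $\mathcal N_n(A)$. The two projections of a component of $\Delta_n$ become equal after composition with $A^n$. So the component has bidegree $(d,d)$ for some $1\le d\le m^n$.

**Lemma 6.1.** *There is $\kappa=\kappa(m)$ such that, for every non-special $A\in\mathrm{Rat}_m$, all members of $\mathcal N_\kappa(A)$ have genus at least two.*

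*Proof.* Let $Z_n$ be the set of non-special $A\in\mathrm{Rat}_m$ for which $\mathcal N_n(A)$ has a member of genus at most one. Then $Z_{n+1}\subset Z_n$.

Suppose that $A$ belongs to every $Z_n$. Since $\mathcal N_1(A)$ is finite, one of its members $C$ satisfies condition 1 of Theorem C with $B=A$. By the equivalence just proved and (3), $(A^k,A^k)(C)=C$ for some $k\ge1$. But $(A^k,A^k)(C)$ is the diagonal, and $C$ is not. Hence $\bigcap_nZ_n=\varnothing$.

Next, each $Z_n$ is constructible. The special locus is constructible by Chevalley's theorem, because the equation $\sum(1-1/\nu)=2$ in (F1) allows only finitely many signatures. Now let $S$ be any irreducible subvariety of $\mathrm{Rat}_m$. After shrinking $S$ and making a finite base change, the normalized components of $\Delta_n$ form smooth projective families with connected fibres. So their genera, and whether they lie in $\Delta_{n-1}$, are constant on a dense open subset of $S$. Constructibility follows by Noetherian induction.

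Suppose that all $Z_n$ are non-empty. Their Zariski closures stabilize. Let $S$ be an irreducible component of the limiting closure. Each $Z_n$ contains a dense Zariski open subset of $S$. By Baire's theorem, the $Z_n$ have a common point, a contradiction. So some $Z_\kappa$ is empty. ∎

**Lemma 6.2.** *If $A$ is non-special and $C\in\mathcal N_n(A)$ has bidegree $(d,d)$, then $d\ge m^{n-2\kappa}$.*

*Proof.* We may assume $n\ge\kappa$. Let $C'\in\mathcal N_\kappa(A)$ be the image of $C$ under $(A^{n-\kappa},A^{n-\kappa})$, and let $(d',d')$ be its bidegree. Comparing first projections, the map $C\to C'$ has degree
$$\delta=m^{n-\kappa}d/d'\ge m^{n-2\kappa}d .$$
The arithmetic genus of $C$ is $(d-1)^2$. By Riemann–Hurwitz and Lemma 6.1,
$$d^2\ge g(C)-1\ge\delta\,(g(C')-1)\ge m^{n-2\kappa}d .\qquad∎$$

Put $D=m^{2\kappa}$ and $N=D\,T(m,D)$.

**Proposition 6.3.** *Let $A$ be non-special, and let $L\subset\Omega$ be a function field containing some $K_j$. If $i$ is the largest integer with $K_i\subset L$, then $L\subset K_{i+N}$.*

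*Proof.* Renumber so that $i=0$. Choose $n\ge1$ with $L\subset K_n$, and write $L=\mathbb C(Y(x_n))$. Then $A^n=X\circ Y$ with $\deg X=[L:K_0]$.

The curve $Y(x)=Y(y)$ is contained in $\Delta_n$. It is not contained in $\Delta_{n-1}$. Otherwise $A^{n-1}$ would be constant on the fibres of $Y$, giving $x_1\in L$. So this curve has a component in $\mathcal N_n(A)$.

By Lemma 6.2, $\deg Y\ge m^{n-2\kappa}$. Hence $[L:K_0]\le D$, and Corollary 3.2 gives $L\subset K_N$. ∎

*Proof of Theorem A.* Let $A^n=X\circ Y$ with $n\ge N$. Put $y=Y(x_n)$, so that $K_0\subset\mathbb C(y)\subset K_n$. By Proposition 6.3,
$$K_i\subset\mathbb C(y)\subset K_{i+N}$$
for some $i\ge0$. These inclusions remain true if we replace $i$ by $\min(i,n-N)$.

Write $x_i=X'(y)$ and $y=Y'(x_{i+N})$. Then $X=A^i\circ X'$, $Y=Y'\circ A^{n-N-i}$ and $X'\circ Y'=A^N$. ∎

## 7. The uniform bounds in Theorem C

**Proposition 7.1.** *If $A$ is non-special of degree $m$, the index of $\langle\sigma\rangle$ in $\Gamma=\operatorname{Aut}(\Omega/\mathbb C)$ is bounded in terms of $m$.*

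*Proof.* Let $H=\{g\in\Gamma:g(K_0)=K_0\}$. By Proposition 4.1, $H$ acts faithfully on $K_0$ by Möbius transformations.

Let $S\subset\mathbb P^1$ be the union of the branch loci of all extensions $L/K_0$ with $L\subset\Omega$ and $[L:K_0]\le m^2$. This set is $H$-invariant. By Corollary 3.2,
$$V(A^2)\subset S\subset V(A^{n_0}),\qquad n_0=m^2\,T(m,m^2).$$

We have $|V(A^2)|\ge3$. Otherwise $V=V(A^2)=V(A)$ would consist of two points, with $A^2$ totally ramified over both. This gives $A^{-1}(V)\subset V$, so $A$ would be special. Therefore $|H|\le|S|^3$, which is bounded in terms of $m$.

There are at most $2^{m^N}$ fields between $K_0$ and $K_N$. So the set
$$\mathcal T=\{g\in\Gamma:K_0\subset g(K_0)\subset K_N\}$$
has at most $2^{m^N}|H|$ elements.

Let $g_1,\dots,g_q$ represent distinct cosets $\langle\sigma\rangle g$. Choose $n$ so large that $K_0\subset g_u(K_n)$ for every $u$. By Proposition 6.3, there are integers $i_u$ with $\sigma^{-i_u}g_u\sigma^n\in\mathcal T$. These $q$ elements are distinct, so $q\le|\mathcal T|$. ∎

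*End of the proof of Theorem C.* Return to (4) and (5). By Proposition 3.3, the numbers $r$, $s$ and $\deg\tilde A$ are bounded in terms of $\deg A$ and $\deg B$.

Apply Proposition 7.1 to the $\tilde A$-tower. It gives $\tilde\tau^{b'}=\tilde\sigma^{a'}$ for some bounded $b'\ge1$ and some $a'\in\mathbb Z$. Since $\tilde\sigma$ has infinite order, comparison with (4) gives $a'b=ab'$. So $a'\geq1$.

Thus (5) holds with $k=ra'$ and $l=sb'$ as the exponents. The number $l$ is bounded, and so is $k$, by (3).

If $C$ is $(A,B)$-periodic, then condition 2 holds with equal exponents, and (3) gives $\deg A=\deg B=m$. Applying (3) to the bounded pair $(k,l)$ gives $k=l$. The period is therefore bounded in terms of $m$, and we take $P(m)$ to be the factorial of this bound. ∎

**Remark.** In the setting of Theorem C, suppose that $C$ contains infinitely many points $(A^i(\alpha),B^j(\beta))$ for fixed $\alpha,\beta$. For each $n$, all but finitely many of them have $i,j\ge n$. So $(A^n,B^n)^{-1}(C)$ has infinitely many points over one finitely generated field. By Faltings' theorem [F], condition 1 holds, and hence so does condition 2.

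When $C$ is the diagonal, this says that $A$ and $B$ have a common iterate if two of their orbits have infinite intersection. That was proved for polynomials in [GTZ], and for tame and for special functions in [P3]. We record it only as a by-product, since a proof of the closely related dynamical Mordell–Lang conjecture for split maps was recently announced by Y. Zhang [Z].

## 8. Proof of Theorem B

Let $\mathcal B_n\subset\mathrm{Rat}_m$ be the set of $A$ such that $A^n$ has a non-trivial decomposition. These sets are increasing and invariant under conjugation, and they are constructible by Chevalley's theorem. Their union is the complement of $U_m$.

**Each $\mathcal B_n$ is Zariski closed.** Since it is constructible, it suffices to prove that it is closed in the classical topology. Let $A_s\to A$, and let $A_s^n=X_s\circ Y_s$ be non-trivial decompositions. We may assume that the degrees of $X_s$ and $Y_s$ do not depend on $s$.

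The numerator and denominator of $Y_s$ span a plane in a fixed space of polynomials. By compactness of the Grassmannian, we may pass to a subsequence and modify $X_s,Y_s$ by Möbius transformations so that this numerator and denominator converge to linearly independent polynomials. Then $Y_s$ converges to a non-constant $Y$, locally uniformly off a finite set.

Passing to a further subsequence, $X_s$ converges in the same sense to some $X$. We get $X\circ Y=A^n$. So neither degree drops, and the convergence is uniform.

Suppose that $Y=\mu\circ A^j$. Fix $w\notin V(A^n)$, and for large $s$ identify $A_s^{-n}(w)$ with $A^{-n}(w)$ by continuity. The partitions of this set into fibres of $Y_s$ and into fibres of $A_s^j$ both refine the partition into fibres of $A^j$. All three have parts of size $m^j$, so they coincide.

A block system of the monodromy group determines the corresponding right factor up to a Möbius transformation. Hence $A_s^n=X_s\circ Y_s$ is trivial, a contradiction. So $A\in\mathcal B_n$.

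**The sequence $\mathcal B_n$ stabilizes.** By Theorem A, a non-special function outside $\mathcal B_N$ lies in $U_m$.

A flexible Lattès map is induced on $E/\{\pm1\}$ by a map $z\mapsto az+b$ of an elliptic curve $E$, with $a\in\mathbb Z$ and $|a|\ge2$. It factors through $(E/H)/\{\pm1\}$ for a subgroup $H\subset E[a]$ of order $|a|$. So it belongs to $\mathcal B_1$.

By (F1), only finitely many conjugacy classes remain. Hence $\bigcup_n\mathcal B_n=\mathcal B_{N_1}$ for some $N_1$, and $U_m$ is Zariski open.

**Indecomposable polynomials.** Let $A$ be an indecomposable polynomial of degree $m$. By Ritt's first theorem [R1], all decompositions of a polynomial into indecomposable factors have the same multiset of degrees. So every right factor of $A^n$ has degree $m^j$ for some $j$. The monodromy group contains a full cycle, so this factor equals $\mu\circ A^j$ for a Möbius transformation $\mu$. Thus $A\in U_m$.

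The polynomial $z^m+z$ is an example. Its finite critical points are simple and have distinct images, so its monodromy group is $S_m$.

**Degree two.** Let $\Sigma_n$ be the group of Möbius transformations $\mu$ with $A^n\circ\mu=A^n$, and write $\Sigma_1=\{1,\mu_A\}$. Both $\Sigma_n$ and the monodromy group of $A^n$ are $2$-groups. So every right factor of $A^n$ of degree greater than one has a right factor of degree two, whose deck involution lies in $\Sigma_n$. If $\Sigma_n=\Sigma_1$ for all $n$, induction therefore gives $A\in U_2$, as in [P1].

Suppose that $A\notin U_2$, and take the least $n$ with $\Sigma_n\ne\Sigma_1$. A proper subgroup of a finite $2$-group is properly contained in its normalizer. So some $\mu\in\Sigma_n\setminus\Sigma_1$ normalizes $\Sigma_1$. Then $A\circ\mu=\delta\circ A$ with $1\ne\delta\in\Sigma_{n-1}=\Sigma_1$. Hence $\delta=\mu_A$, and $\mu_A$ preserves $V(A)$.

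The fixed points of $\mu_A$ are the critical points of $A$. If $\mu_A$ fixed both critical values, $A$ would be conjugate to $z^{\pm2}$. These maps lie in $U_2$, because their iterates are cyclic coverings of degree $2^n$. So $\mu_A$ interchanges the critical values.

Conversely, suppose that $\mu_A$ interchanges them. Then $\mu_A$ lifts through $A$, so $|\Sigma_2|=4$. No critical value is a critical point, so $A^2$ has no point of local degree four, and $\Sigma_2$ is the Klein four-group. Its three subgroups of order two give three inequivalent decompositions of $A^2$. Hence $A\notin U_2$. ∎
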